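\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Strichartz and decay estimates for cubic NLS]
{Strichartz and $L^p$ decay estimates for the defocusing cubic
Schr\"odinger equation on the line: the full linear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the one-dimensional defocusing cubic Schr\"odinger equation are
shown to satisfy, globally in time, all the Strichartz estimates of the free
equation, including the endpoint $L^4_tL^\infty_x$. They also satisfy the free
$L^p$--$L^{p'}$ decay estimates for all $1<p\le2$. The constants are absolute,
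and no smallness, smoothness or weighted hypothesis is imposed. Both results
follow from an exact representation of the solution by a linear integral
operator whose kernel depends on the solution, resembling one used by Christ and
Kiselev. The main step is a nonlinear van der Corput estimate for this kernel.
\end{abstract}

\maketitle

\section{Introduction and main results.}

This paper concerns the decay in time of solutions of
\begin{equation}\label{nls}
iq_t+q_{xx}=2|q|^2q,\qquad q(x,0)=q_0(x),\qquad x\in\R .
\end{equation}
When the right-hand side is deleted, decay is expressed by two families of
inequalities (see \cite{KT}). These are the Strichartz estimates
\begin{equation}\label{str}
\|q\|_{L^k_tL^r_x(\R^2)}\le C\|q_0\|_2,\qquad
\frac2k+\frac1r=\frac12,\quad 4\le k\le\infty,
\end{equation}
and the dispersive estimates
\begin{equation}\label{disp}
\|q(t)\|_{p'}\le C|t|^{\frac12-\frac1p}\|q_0\|_p,\qquad
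\frac1p+\frac1{p'}=1,\quad 1\le p\le2 .
\end{equation}
We ask whether they remain true for \eqref{nls}. The nonlinearity is of long
range, so the solutions do not approach free waves, and iteration of Duhamel's
formula loses control at large times. Nor is there an easier small data
problem, since the scaling $q\mapsto\mu q(\mu x,\mu^2t)$ makes $\|q_0\|_p$
arbitrarily small when $p>1$.

Let us recall what is known. Schwartz data give global Schwartz solutions.
The solution map extends continuously to $L^2$, by Tsutsumi \cite{Ts}, and to
a jointly continuous map $\R\times H^s\to H^s$ for every $s>-\frac12$, by
Harrop-Griffiths, Killip and Visan \cite{HKV}. Since
$L^p\subset H^{\frac12-\frac1p}$, this defines the solution for $q_0\in L^p$,
$1<p\le2$. A local theory in these $L^p$ spaces was given by Zhou \cite{Zh}.

For data in weighted spaces there are precise asymptotics. They were found by
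Zakharov and Manakov \cite{ZM} and proved by Deift and Zhou \cite{DZ} for
$(1+|x|)q_0\in L^2$; for small data see Hayashi and Naumkin \cite{HN}.
Recently Chen \cite{Ch} obtained an asymptotic formula for all $L^2$ data.
Its error is measured in $L^2$, so it does not control the norms in
\eqref{str} or \eqref{disp}.

Space-time bounds without weights have come from interaction Morawetz
identities. Planchon and Vega \cite{PV}, and Colliander, Grillakis and
Tzirakis \cite{CGT}, proved that $H^1$ solutions belong to $L^6(\R^2)$. Ifrim
and Tataru \cite{IT} proved \eqref{str} with $k=r=6$ for all $L^2$ data, which
gives the range $k\ge6$; see \cite{IMT} for negative regularity. To our
knowledge the range $4\le k<6$ has remained open, as has \eqref{disp} for every
$1<p<2$. For the quintic equation, whose solutions do scatter, decay estimates
with constants depending on the mass are proved in \cite{FKVZ}.

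We settle both questions.

\begin{theorem}\label{T1}
There is an absolute constant $C$ such that every solution of \eqref{nls} with
$q_0\in L^2(\R)$ satisfies all the estimates \eqref{str}. In particular,
\[
\Big(\int_\R\|q(t)\|_\infty^4\,dt\Big)^{1/4}\le C\|q_0\|_2 .
\]
\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $C$ such that, for $1<p\le2$, every solution of
\eqref{nls} with $q_0\in L^p(\R)$ satisfies \eqref{disp} for all $t\ne0$.
\end{theorem}

\begin{corollary}
If $(1+|x|)^{\alpha}q_0$ is bounded, $\frac12<\alpha<1$, then
$\|q(t)\|_r=O(|t|^{\frac1r-\frac12})$ for $2\le r<\frac1{1-\alpha}$.
\end{corollary}

The two theorems are consequences of a general statement, which places each
solution inside a linear theory.

\begin{theorem}\label{T3}
Let $q$ be a Schwartz solution of \eqref{nls}. There are linear isometries
$V_t:L^2(\R)\to L^2(\R;\ell^2)$, depending on $q$, such that $V_tq(t)$ is
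independent of $t$. For $t\ne t'$ the operator $V_t^*V_{t'}$ has a continuous
kernel, and
\begin{equation}\label{ker}
|K(x,t;y,t')|\le C|t-t'|^{-1/2}
\end{equation}
with an absolute constant $C$.
\end{theorem}

Thus $q(t)=V_t^*V_0q_0$. For slowly decaying data the corresponding integral
need not converge absolutely, but it converges almost everywhere.

\begin{theorem}\label{T4}
Let $q_0\in L^p$, $1<p\le2$. There is a kernel $K$, a weak limit of the kernels
in Theorem \ref{T3}, such that $|K(x,t;y,0)|\le C|t|^{-1/2}$ and
\[
q(x,t)=\lim_{R\to\infty}\int_{-R}^RK(x,t;y,0)q_0(y)\,dy
\quad\text{for a.e. }(x,t).
\]
The supremum over $R$ of the moduli of these integrals satisfies \eqref{str}
with $k=4$ if $p=2$. If $p<2$ it satisfies \eqref{disp} for a.e.\ $t$, with a
constant depending on $p$.
\end{theorem}

\noindent\emph{Remarks.} 1. The exponents are optimal. Replacing $q_0$ by
$\epsilon q_0$ and letting $\epsilon\to0$, one sees that any such estimate for
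\eqref{nls} implies the same estimate for the free equation. For the focusing
equation solitons rule out both families.

2. The proof of Theorem \ref{T2} also covers $p=1$ when $q_0\in L^1\cap L^2$.
The intermediate exponents do not follow from this case and the conservation
of mass, because the solution map is nonlinear.

3. We do not know the best constant in \eqref{ker}. We obtain no estimates for
differences of solutions or for the equation with a forcing term. Unlike
\cite{IT}, we use complete integrability in an essential way.

\medskip

The plan of the proof has a parallel in the paper of Christ and Kiselev \cite{CK} on
Schr\"odinger operators with slowly decaying potentials. There too the unknown
depends nonlinearly on the data. They put the potential into the kernel of a
linear operator, the kernel being the square of a WKB solution. They prove an
$L^2$ bound for arbitrary arguments, interpolate with the $L^1$--$L^\infty$
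bound, and only then apply the operator to the potential itself. A dyadic
decomposition into intervals of equal mass controls the truncated integrals
and the multilinear remainders. We take the kernel from the square of an exact
solution of the Lax pair, so that there are no remainders, and we use their
decomposition for Theorem \ref{T4}. The $L^1$--$L^\infty$ bound, immediate in
\cite{CK}, is here the main difficulty.

Section 2 constructs the isometries. In Section 3 we show that the rotation
angle of a transfer matrix between two different times has exactly one
critical point. Section 4 proves that the associated complex phase grows at
least quadratically, and Section 5 deduces \eqref{ker}. The remaining theorems
are proved in Section 6.

Formally, the limit $t\to\infty$ of \eqref{disp} is the nonlinear
Hausdorff--Young inequality for the scattering transform. That inequality
follows from \cite{CK2}. The uniformity of its constant, asked for in
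\cite{MTT}, was recently proved by Suragan \cite{Su}. His inequality on the
line can also be read off from Lemmas \ref{iso} and \ref{cons}. We claim no
priority for it, or for the equal-time identity behind it. What is new here is
the comparison of different times.

\section{Transfer matrices and a linear representation.}

In Sections 2--5, $q$ is a Schwartz solution. We write $\C_+$ for the upper
half-plane, $\D$ for the unit disc, and $F^\#(z)=\overline{F(\bar z)}$. The
letters $C,c$ denote positive absolute constants. Constants in $O(\cdot)$ may
depend on the solution and on the points considered; they never enter the
final bounds.

Let $J=\operatorname{diag}(1,-1)$. Equation \eqref{nls} is the compatibility
condition of the Zakharov--Shabat system
\begin{equation}\label{lax}
\psi_x=X\psi,\qquad
\psi_t=-zX\psi+i\begin{pmatrix}-|q|^2&q_x\\-\bar q_x&|q|^2\end{pmatrix}\psi,
\end{equation}
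where $X=\frac{iz}2J+\left(\begin{smallmatrix}0&q\\ \bar q&0\end{smallmatrix}\right)$.
For points $P=(x,t)$ and $Q=(y,t')$, the transfer matrix is defined by
$\psi(P)=T(P,Q;z)\psi(Q)$. It is entire in $z$ and has the form
\[
T=\begin{pmatrix}A^\#&B^\#\\B&A\end{pmatrix},\qquad \det T=1 .
\]
We let it act on the Riemann sphere by
$T[\lambda]=(A^\#\lambda+B^\#)/(B\lambda+A)$, and use the same notation for
other invertible matrices.

We use the following standard facts on Jost solutions \cite[Ch.~I]{FT}. Put
$\theta_P=xz-tz^2$. For $z\in\overline{\C_+}$ the system \eqref{lax} has the
fundamental matrix
\[
N(P,z)e^{i\theta_PJ/2},\qquad
N=\begin{pmatrix}a_+&b_-\\b_+&a_-\end{pmatrix},
\]
where $(a_\pm,b_\pm)\to(1,0)$ as $x\to\pm\infty$. The matrix $N$ is analytic in
$\C_+$ and $C^1$ up to the boundary, $\det N$ is independent of $P$, and
\begin{equation}\label{jost}
|a_\pm|^2-|b_\pm|^2\ge1,\qquad N=I+O(|z|^{-1}),\qquad \partial_zN=O(1),
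\end{equation}
locally uniformly in $P$. The first inequality comes from
$\partial_x(|a_\pm|^2-|b_\pm|^2)=\mp2\Im z\,|b_\pm|^2$, and is an equality for
real $z$. With $\Theta=\theta_P-\theta_Q$ we have
\begin{equation}\label{fact}
T=N(P)\,e^{i\Theta J/2}\,N(Q)^{-1}.
\end{equation}

For real $z=s$ let $(\beta,\alpha)=e^{-i\theta_P/2}(b_-,a_-)$, a solution of
\eqref{lax}. Set
\[
\zeta=\beta/\bar\alpha\in\D,\qquad
e(P,s)=\bar\alpha^{-2}\big(\sqrt{n+1}\,\zeta^n\big)_{n\ge0}\in\ell^2 .
\]
The matrix
$\left(\begin{smallmatrix}\bar\alpha&\beta\\ \bar\beta&\alpha\end{smallmatrix}\right)$
solves \eqref{lax} and has determinant one, so
$A=\alpha(P)\overline{\alpha(Q)}-\overline{\beta(P)}\beta(Q)$. Summing the
series, which is that of the Bergman kernel, we get
\begin{equation}\label{gram}
\langle e(Q,s),e(P,s)\rangle=A(P,Q;s)^{-2}.
\end{equation}
In particular $e(P,s)$ is a unit vector. For $g\in L^1\cap L^2$ define
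\[
(V_tg)(s)=\frac1{\sqrt{2\pi}}\int_\R g(x)\,e((x,t),s)\,dx .
\]

\begin{lemma}\label{iso}
$V_t$ extends to an isometry of $L^2(\R)$ into $L^2(\R;\ell^2)$.
\end{lemma}

\begin{proof}
Let $t=t'$ and $x>y$. Then $e^{i(x-y)z/2}A$ is the value at $x$ of the function
$a_-$ for the potential $q\chi_{[y,\infty)}$. Its modulus is therefore at least
one in $\overline{\C_+}$. The equations $\partial_xa_-=\bar qb_-$ and
$\partial_xb_-=izb_-+qa_-$ show that it equals $1+O(1/\Im z)$, uniformly in
$x,y$. Hence $A^{-2}$ is bounded and analytic in $\C_+$, and Poisson's formula
gives
\[
\frac1{2\pi}\int_\R\frac{R^2}{s^2+R^2}A(s)^{-2}ds=\frac R2A(iR)^{-2}
=\frac R2e^{-R|x-y|}\big(1+O(R^{-1})\big).
\]
By \eqref{gram}, interchanging $x$ and $y$ conjugates the left side. Multiply
by $g(y)\overline{g(x)}$, integrate, and let $R\to\infty$. The left side tends
to $\|V_tg\|^2$ by \eqref{gram} and monotone convergence. The right side tends
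to $\|g\|_2^2$.
\end{proof}

\begin{lemma}\label{cons}
$V_tq(t)$ does not depend on $t$.
\end{lemma}

\begin{proof}
The first equation in \eqref{lax} gives $\zeta_x=q\bar\alpha^{-2}$. The $n$th
coordinate of $q\,e$ is thus $\partial_x\zeta^{n+1}/\sqrt{n+1}$. As
$x\to-\infty$, $\zeta\to0$. The solution $(\beta,\alpha)$ is a linear
combination of the solutions $e^{i\theta_P/2}(a_+,b_+)$ and
$e^{-i\theta_P/2}(\bar b_+,\bar a_+)$, with coefficients $b(s)$ and $a(s)$
independent of $P$. So $\zeta\to b(s)/\overline{a(s)}$ as $x\to+\infty$, for
every $t$.
\end{proof}

Now let $t>t'$. By \eqref{jost} and \eqref{fact}, as $z\to\infty$ in
$\overline{\C_+}$,
\begin{equation}\label{asy}
\begin{aligned}
A^{-2}&=e^{i\Theta}\big(1+O(|z|^{-1})\big)&&\text{where }\Im\Theta\ge0,\\
(A^\#)^{-2}&=e^{-i\Theta}\big(1+O(|z|^{-1})\big)&&\text{where }\Im\Theta\le0 .
\end{aligned}
\end{equation}
Here $\Im\Theta=\Im z\,(x-y-2(t-t')\Re z)$. Moving the contour to the vertical
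rays over $\mp R$ shows that $\int_{-\infty}^{-R}A^{-2}$ and
$\int_R^\infty(A^\#)^{-2}$ exist and are $O(R^{-1})$. The improper integral
\begin{equation}\label{K}
K(P;Q)=\frac1{2\pi}\int_\R A(P,Q;s)^{-2}\,ds
\end{equation}
therefore converges, locally uniformly in $x,y$. By \eqref{gram} it is the
kernel of $V_t^*V_{t'}$.

To prove Theorem \ref{T3} it remains to bound \eqref{K}. By symmetry and
scaling we may assume that $t-t'=1$. We fix $P$ and $Q$ until the end of
Section 5, so that $\Theta=(x-y)z-z^2$.

\section{Monotonicity of the rotation angle.}

Let $f_0,f_1$ be the values of $b_-/a_-$ at $Q$ and $P$ respectively, and let
$g_0,g_1$ be those of $b_+/a_+$. These four functions map $\overline{\C_+}$
into $\D$, and
\begin{equation}\label{weyl}
T[f_0]=f_1,\qquad T[1/g_0]=1/g_1 .
\end{equation}
The function $E=A+Bf_0=e^{-i\Theta/2}a_-(P)/a_-(Q)$ has no zeros in
$\overline{\C_+}$. Our substitute for the free phase $i\Theta$ is
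\[
w=-2\log E+i\kappa,\qquad u=\Im w,
\]
where the real constant $\kappa$ is chosen so that $\max_\R u=0$. This is
possible, since $w'=-2iz+O(1)$ by \eqref{jost}.

For $|\lambda|=1$ put $S(z)=S_\lambda(z)=T(z)[\lambda]$. This function is
meromorphic in $\C$ and unimodular on $\R$. By \eqref{fact},
$N(P)^{-1}[S]=e^{i\Theta}N(Q)^{-1}[\lambda]$. As $\det N(P)=\det N(Q)$, this
can be written
\[
\frac S\lambda=E^{-2}\,
\frac{(1-g_1S)(1-f_0/\lambda)(1-f_0g_0)}{(1-f_1/S)(1-g_0\lambda)(1-f_1g_1)} .
\]
Where $|S|=1$, all six factors in parentheses have positive real part. So on
the whole set $\{z\in\overline{\C_+}:|S(z)|=1\}$ there is a continuous branch
$\vartheta_\lambda$ of $\arg(S/\lambda)+\kappa$ such that
\begin{equation}\label{close}
|\vartheta_\lambda-u|\le3\pi .
\end{equation}

\begin{lemma}\label{uni}
There is $s_\lambda\in\R$ such that $\vartheta_\lambda'>0$ on
$(-\infty,s_\lambda)$ and $\vartheta_\lambda'<0$ on $(s_\lambda,\infty)$.
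Moreover $u\ge-6\pi$ at $s_\lambda$ and on the set
$\Gamma_\lambda=\{z\in\C_+:|S_\lambda(z)|=1\}$.
\end{lemma}

\begin{proof}
Let $D_-$ and $D_+$ be the subsets of $\C_+$ where $|S|<1$ and $|S|>1$.
Suppose that $D_-$ has a bounded component $D$. Then $|S|=1$ on $\partial D$,
so $S$ has a zero in $D$. By Rouch\'e's theorem $S=f_1$ at some point of $D$.
There \eqref{weyl} gives $\lambda=f_0$, which is impossible. The same argument,
with $1/S$ and $g_1$, shows that $D_+$ has no bounded component.

Next consider the closed upper semicircle of large radius $R$. At a point of it
where $|S|=1$, \eqref{jost} and \eqref{fact} give
\[
\Im\Theta=O(R^{-1}),\qquad S'/S=-2iz+O(1).
\]
Such a point lies on one of three arcs of length $O(1)$, around $R$, $iR$ and
$-R$. The angular derivative of $\log|S|$ at the point is $2\Re z^2+O(R)$, and
its sign is determined by the arc. Each arc therefore contains at most one
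such point, and for the outer arcs these points are $\pm R$. It follows that
$D_-$ meets the semicircle in a single arc, on the left, and $D_+$ in a single
arc, on the right. Since all components are unbounded, $D_-$ and $D_+$ are
connected.

Near a real point $s$, $\log S(z)-\log S(s)$ is asymptotic to $i\mu(z-s)^n$
with $\mu\ne0$ real and $n\ge1$. Thus $s$ is the endpoint of a segment in $D_-$
if $\vartheta_\lambda'(s)\ge0$, and of a segment in $D_+$ if
$\vartheta_\lambda'(s)\le0$. Suppose that $s<s'$ and
$\vartheta_\lambda'(s)\le0\le\vartheta_\lambda'(s')$. For large $R$ we could
then join $-R$ to $s'$ in $D_-$, and $s$ to $R$ in $D_+$. These curves would
have to cross, a contradiction. Since $\vartheta_\lambda'=-2s+O(1)$, the first
assertion follows.

At infinity on $\Gamma_\lambda$ we have $\Re z=O(1)$, so $u$ and
$\vartheta_\lambda$ tend to $+\infty$. Hence $\vartheta_\lambda$ attains its
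minimum on $\overline{\Gamma_\lambda}$. It cannot do so in $\C_+$, because
$\log S$ is locally an open map. A real point of $\overline{\Gamma_\lambda}$ is
a critical point of $S$, and so is $s_\lambda$. Thus on
$\overline{\Gamma_\lambda}$ we have
$\vartheta_\lambda\ge\max_\R\vartheta_\lambda\ge-3\pi$, and \eqref{close}
completes the proof.
\end{proof}

Let $d$ be the distance in $\C_+$ given by the metric $|dz|/\Im z$.

\begin{lemma}\label{contr}
The set $\{z\in\C_+:u<-6\pi\}$ is the disjoint union of two open sets
$\Omega_-$ and $\Omega_+$, with $T[\overline\D]\subset\D$ on $\Omega_-$ and
$T^{-1}[\overline\D]\subset\D$ on $\Omega_+$. For $z_\pm\in\Omega_\pm$,
\begin{equation}\label{order}
\Re w(z_-)-\Re w(z_+)\le2\,d(z_-,z_+).
\end{equation}
\end{lemma}

\begin{proof}
If $u(z)<-6\pi$, then by Lemma \ref{uni} the image of the unit circle under
$T(z)$ lies entirely inside or entirely outside the unit circle. This defines
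$\Omega_-$ and $\Omega_+$, and the inclusions follow from \eqref{weyl}. The
derivative of $\lambda\mapsto T[\lambda]$ at $f_0$ is $E^{-2}$. By the
Schwarz--Pick lemma,
\[
\Re w+\log(1-|f_0|^2)-\log(1-|f_1|^2)
\]
is nonpositive on $\Omega_-$ and nonnegative on $\Omega_+$. By the same lemma,
$|\nabla\log(1-|f_j|^2)|\le1/\Im z$. This gives \eqref{order}.
\end{proof}

\section{Growth estimates for the phase.}

The aim of this section is to show that $w$ cannot be much flatter than $z^2$.

\begin{theorem}\label{diam}
Let $\gamma$ be a real interval, or an analytic arc in $\overline{\C_+}$ with a
real endpoint. If $|w|\le M$ on $\gamma$, where $M\ge1$, then
$\operatorname{diam}\gamma\le C\sqrt M$.
\end{theorem}

We replace $w$ by a nearby function $F$ that is almost univalent, and apply
the length--area method of Ahlfors \cite{Ah}. Fix $z_0=s_0+i\eta_0\in\C_+$ and
put
\[
\Delta=\{|z-z_0|\le\eta_0/2\},\qquad \sigma=1+\max_\Delta|w| .
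\]
Let $\mathcal P$ denote the Poisson integral. Take $\lambda=1$ in Lemma
\ref{uni}, and let $\phi$ be the analytic function in $\C_+$ with
\[
\Im\phi=\mathcal P[\vartheta_1-\vartheta_1(s_1)-u],\qquad \Re\phi(z_0)=0 .
\]
By \eqref{close}, $|\Im\phi|\le6\pi$. Consequently
\begin{equation}\label{phi}
|\phi'(z)|\le C/\Im z,\qquad \mathcal P[|\phi|^2](z_0)\le C .
\end{equation}
The boundary function is also Lipschitz, so $\phi$ is continuous in
$\overline{\C_+}$ and is $O(\log|z|)$ at infinity. Set
\[
F=w+\phi=-iz^2+O(|z|),\qquad U=\Im F .
\]
On $\R$ we have $U=\vartheta_1-\vartheta_1(s_1)$. This function is real
analytic, so $F$ continues analytically across $\R$. The set $\{U<-12\pi\}$ is
the union of the two sets $W_\pm=\Omega_\pm\cap\{U<-12\pi\}$. We also put
$W_0=\{U>0\}$.

\begin{lemma}\label{sheets}
{\rm(a)} $F$ takes each value at most twice in $\C_+$.

{\rm(b)} There are analytic branches $Z_\pm:G_\pm\to\C_+$ of $F^{-1}$, with
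$W_0\cup W_\pm\subset Z_\pm(G_\pm)$. Both $G_\pm$ contain $\C_+$, where
$Z_-=Z_+$. With each of its points, $G_-$ contains the horizontal ray to the
left of that point, and $G_+$ the ray to the right. If $\omega\in G_\pm$ and
$\Im\omega<-12\pi$, then $Z_\pm(\omega)\in W_\pm$.

{\rm(c)} Suppose that a path in $\C_+$ goes from $W_\pm$ to $W_0$, that $U$ is
strictly increasing along it, and that $F'\ne0$ on it. Then it lies in
$Z_\pm(G_\pm)$.
\end{lemma}

\begin{proof}
Fix a real $h$. The level set $\{U=h\}$ meets each large semicircle in exactly
two points, near the directions $\pi/4$ and $3\pi/4$, where $F'=-2iz+O(1)$. So
it has two ends at infinity. On the left end $\Re F\to-\infty$ and $|S_1|<1$.
On the right end $\Re F\to+\infty$ and $|S_1|>1$. If $h>0$ it does not meet
$\R$. If $h<0$ it meets $\R$ transversally in two points. We have $|S_1|<1$
just above the left one and $|S_1|>1$ just above the right one. Thus $U-h$
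vanishes at most four times on the boundary of a large half-disc, and (a)
follows from the argument principle.

In $\C_+$ the level set is a graph whose vertices are the critical points of
$F$ on it. They have degree at least four, and there are no cycles, by the
maximum principle. Such a graph with only two ends is a single edge, and
$\Re F$ is strictly monotone along it. This applies to the whole level set if
$h>0$. It applies separately to the parts in $\Omega_-$ and $\Omega_+$ if
$h<-12\pi$. Define $Z_-$ first near the left ends, and continue it to the right
along each horizontal line until it reaches a critical point or the real axis.
Define $Z_+$ in the same way from the right ends. This proves (b), and shows
that $W_0$ and $W_\pm$ are connected.

For (c), take the minus sign and let $-12\pi\le h\le0$. The path crosses
$\{U=h\}$ at one point $z_1$. The image under $Z_-$ of a vertical segment far
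to the left is another such path. It crosses at a point $z_2\ne z_1$ of the
edge containing the left end. As $W_-$ and $W_0$ are connected, $z_1$ and $z_2$
can be joined by an arc in $\{U<h\}$ and by an arc in $\{U>h\}$. Inside the
resulting Jordan curve the level set has only the two ends $z_1,z_2$. So these
points lie on the same edge, and $z_1\in Z_-(G_-)$.
\end{proof}

The two sheets $F(W_\pm)$ may overlap, but \eqref{order} limits the effect of
this.

\begin{lemma}\label{arc}
Let $M\ge C$, and let $\gamma\subset\C_+$ be a simple arc on which $|F|=M$ and
$F'\ne0$. Then $\arg F$ varies along $\gamma$ by at most $2\pi+CM^{-1/4}$.
\end{lemma}

\begin{proof}
The argument is strictly monotone along $\gamma$. Suppose that it varies by
more than $2\pi+\delta$, where $M^{-1/4}\le\delta\le1$. Then two disjoint
subarcs of $\gamma$ have the same image, a circular arc of angle $\delta$. As
$F$ is injective on $W_0$, this image lies in the closed lower half-plane. It
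contains an arc $\beta$ of angle $\delta/3$ lying in one quadrant and in
$\{\Im\omega<-12\pi\}$. As $F$ is injective on each of $W_\pm$, one lift of
$\beta$ is in $W_-$ and the other is in $W_+$.

Follow $\gamma$ from the lift in $W_-$ towards the other lift. It stays in
$W_-$ while $U<-12\pi$, and afterwards $U$ increases until $F=iM$. By Lemma
\ref{sheets}, this part of $\gamma$ lies in $Z_-(G_-)$. Hence $G_-$ contains
$\C_+$, the leftward rays from $\beta$, and the set
\[
\{\Re\omega<-M,\ \Im\omega\ge\min\nolimits_\beta\Im\}.
\]
The mirror statement holds for $G_+$.

Divide $\beta$ into three equal arcs. Each has width and height at least
$\ell=cM\delta^2$. The leftward rays from the rightmost third cover a
half-strip of height $\ell$, which extends to the right as far as the middle
third does. Let $\omega_-$ be the point of its midline at distance $\ell/3$
from its end. Choose $\omega_+$ in the same way, using the rightward rays from
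the leftmost third. Then $\Re\omega_--\Re\omega_+\ge\ell/3$, and
$z_\pm=Z_\pm(\omega_\pm)\in W_\pm$.

Join $\omega_\pm$ to $iM$ by going horizontally to $\Re\omega=\pm2M$, then up
to $\Im\omega=M$, and then horizontally again. This path has length at most
$CM$, and its $\ell/3$-neighborhood lies in $G_\pm$. The Schwarz--Pick lemma
gives $d(z_\pm,Z_\pm(iM))\le CM/\ell$. Since $Z_-(iM)=Z_+(iM)$, \eqref{order}
and \eqref{phi} yield
\[
\ell/3\le\Re F(z_-)-\Re F(z_+)\le C\,d(z_-,z_+)\le CM/\ell .
\]
Therefore $\delta^4\le C/M$.
\end{proof}

\begin{lemma}\label{major}
$\mathcal P[\log^+(|F|/\sigma)](z_0)\le C$, and the same holds with $w$ in
place of $F$.
\end{lemma}

\begin{proof}
By \eqref{phi}, $|F|\le C\sigma$ on $\Delta$. Let $|\omega|=\sigma$. By Lemma
\ref{sheets}(a) and the Poisson--Jensen formula, $\mathcal P[\log|F-\omega|]$
equals $\log|F-\omega|$ plus at most two Green functions of $\C_+$. The mean of
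a Green function over $\Delta$ is at most $C$, wherever its pole lies. Taking
means over $\Delta$, we get
$\mathcal P[\log|F-\omega|](z_0)\le\log\sigma+C$. The mean of $\log|F-\omega|$
over $|\omega|=\sigma$ is $\log\sigma+\log^+(|F|/\sigma)$, which proves the
first claim. The second follows from it and \eqref{phi}.
\end{proof}

\begin{lemma}\label{growth}
$\eta_0^2\le C\sigma$.
\end{lemma}

\begin{proof}
Let $M_0=C\sigma$ with $C$ large. Consider $M\ge M_0$ which is not the modulus
of a critical value of $F$. The component of $\{|F|<M\}$ containing $z_0$ is
bounded, and one of the analytic curves forming its boundary in $\C_+$
separates $z_0$ from infinity. Call it $\gamma_M$. If it were a closed curve in
$\C_+$, the harmonic majorant $\mathcal P[\log^+(|F|/\sigma)]$ would be at
least $\log(M/\sigma)$ on it, and hence at $z_0$. Lemma \ref{major} excludes
this. So $\gamma_M$ has its endpoints on $\R$, and it meets the vertical ray
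above $z_0$.

Let $\rho=|z-s_0|^{-1}$ for $|z-s_0|\ge\eta_0$, and $\rho=2\pi/\eta_0$
otherwise. Then $\int_{\gamma_M}\rho\,|dz|\ge\pi$. This is clear if $\gamma_M$
comes within $\eta_0/2$ of $s_0$. If it does not, the integral is at least the
variation of $\arg(z-s_0)$ along $\gamma_M$. By the Cauchy--Schwarz inequality
and Lemma \ref{arc},
\[
\frac{\pi^2}{2\pi+CM^{-1/4}}\le\int_{\gamma_M}\rho^2\,\frac{M}{|F'|}\,|dz| .
\]
If $R$ is large, all the curves $\gamma_M$ with $M\le R^2/2$ lie in
$\{|z-s_0|\le R\}$. Integrate with respect to $dM/M$ and use the coarea
formula:
\[
\frac\pi2\log\frac{R^2}{M_0}-C\le\iint_{\C_+\cap\{|z-s_0|\le R\}}\rho^2
\le\pi\log\frac R{\eta_0}+C .
\]
The terms containing $R$ cancel, and $\eta_0^2\le CM_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diam}]
Let $s_0$ be a real endpoint of $\gamma$, and take
$\eta_0=4\max_\gamma|z-s_0|$. The circular projection of $\gamma$ about $s_0$
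is an interval of length $\eta_0/4$. By Hall's lemma \cite[Ch.~12]{Du}, the
harmonic measure of $\gamma$ in $\C_+\setminus\gamma$ is therefore at least $c$
at each point of $\Delta$. The subharmonic function
\[
\log(|w|/\sigma)-\mathcal P[\log^+(|w|/\sigma)]
\]
is nonpositive in $\C_+$, and is at most $\log(M/\sigma)$ on $\gamma$. If
$M<\sigma$, it is thus at most $c\log(M/\sigma)$ on $\Delta$. Lemma \ref{major}
and Harnack's inequality then give $\sigma\le1+C\sigma(M/\sigma)^c$. In all
cases $\sigma\le CM$, and Lemma \ref{growth} finishes the proof.
\end{proof}

\section{Estimate of the kernel.}

We split the integral \eqref{K} into three parts. Near the maximum of $u$ we
estimate it absolutely. The two tails are moved to curves of steepest descent.

On $\R\cup\Omega_-$ the disc $T[\D]$ is contained in $\D$. Its radius is
$(|A|^2-|B|^2)^{-1}$, so $|A|^2-|B|^2\ge1$ and $(2|A|)^{-1}\le|E|\le2|A|$. On
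this set
\[
L=w+2\log(1+f_0B/A)
\]
is therefore a branch of $\log A^{-2}+i\kappa$, and
\begin{equation}\label{L}
\Re L\le0,\qquad |\Im L-u|\le\pi,\qquad |\Re w|\le|\Re L|+\log4 .
\end{equation}
Let $I_0\subset I$ be the smallest intervals containing the real points where
$u\ge-6\pi$ and $u\ge-22\pi$ respectively. By Lemma \ref{uni} and
\eqref{close}, all the points $s_\lambda$ lie in $I_0$, and
\begin{equation}\label{var}
|u|\le28\pi\ \text{ on }I,\qquad \int_I|\vartheta_\lambda'|\,ds\le56\pi .
\end{equation}

\begin{lemma}\label{middle}
We have $\int_I|A|^{-2}ds\le C$. For $n\ge1$, the set
$X_n=\{s\in I:|A|^{-2}\ge e^{-n}\}$ can be covered by $Ce^n$ intervals of
length $C\sqrt n$.
\end{lemma}

\begin{proof}
For real $s$ write $T[0]=re^{i\varphi_0}$, so that
$\epsilon:=|A|^{-2}=1-r^2$. Write $S_\lambda=e^{i(\varphi_0+\varphi)}$.
Normalized arc length $dm(\lambda)$ corresponds to the Poisson measure
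$dP_r(\varphi)$. The derivative $\partial_sS_\lambda$ is a quadratic polynomial
in $S_\lambda$ whose coefficients do not depend on $\lambda$. Hence
\[
\vartheta_\lambda'=\xi_0+\xi_1\cos\varphi+\xi_2\sin\varphi
\]
with real $\xi_j=\xi_j(s)$. Differentiating $T[0]=\int S_\lambda\,dm$, we find,
where $r>0$,
\[
r'=-\xi_2\int\sin^2\varphi\,dP_r=-\xi_2\epsilon/2 .
\]
So $|\epsilon'|\le|\xi_2|\epsilon$. Since $dP_r$ is even,
\[
\int|\vartheta_\lambda'|\,dm\ge|\xi_2|\int|\sin\varphi|\,dP_r
=\frac{|\xi_2|\epsilon}{\pi r}\log\frac{1+r}{1-r}
\ge c|\epsilon'|\log\frac e\epsilon .
\]
Where $r=0$ we have $\epsilon'=0$. Let $\nu(h)$ be the number of solutions of
$\epsilon=h$ in $I$. Then \eqref{var} gives
\[
\int_0^1\nu(h)\log(e/h)\,dh\le C .
\]
The set $\{s\in I:\epsilon>h\}$ has at most $\nu(h)+1$ components. On each of
them $|w|\le C\log(e/h)$, by \eqref{L} and \eqref{var}. By Theorem \ref{diam}
each has length at most $C\sqrt{\log(e/h)}$. Integration in $h$ proves the
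first claim. For the second, choose $h\in(e^{-n}/2,e^{-n})$ with
$\nu(h)\le Ce^n$.
\end{proof}

\begin{lemma}\label{tails}
There are $s_-,s_+\in I$ such that
\[
\Big|\int_{-\infty}^{s_-}A^{-2}ds\Big|+\Big|\int_{s_+}^\infty A^{-2}ds\Big|\le C .
\]
\end{lemma}

\begin{proof}
On $\R$ we have $\arg(S_\lambda/\lambda)=-2\arg(A+B\lambda)$, and hence
$(\Im L)'=\int\vartheta_\lambda'\,dm$. This is positive to the left of $I_0$.
For each $h\in[-21\pi,-20\pi]$ there is thus a unique point $s(h)$ to the left
of $I_0$ where $\Im L=h$. By \eqref{L} it belongs to $I$.

The points just above $s(h)$ lie in $\Omega_-$. Let $\gamma_h$ be the curve
$\Im L=h$ that enters $\C_+$ at $s(h)$; along it $\Re L$ decreases. We discard
the countably many $h$ for which it meets a critical point. On $\gamma_h$ we
have $-22\pi\le u\le-19\pi$, so it cannot leave $\Omega_-$ through a point of
$\C_+$. Nor can it return to $\R$. Indeed, $u\ge-12\pi$ on $I_0$; to the right
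of $I_0$ the axis borders on $\Omega_+$; and to the left $\Im L$ is strictly
monotone. So $\gamma_h$ goes to infinity. As $u$ is bounded and $|S_1|<1$ on
it, it does so in the direction $3\pi/4$.

Consider the region between $\gamma_h$ and $(-\infty,s(h))$. On its boundary
$u\le-19\pi$. Near infinity it lies in a sector of opening $\pi/3$, and
$u=O(|z|^2)$. By the Phragm\'en--Lindel\"of principle $u\le-19\pi$ throughout.
The region is therefore contained in $\Omega_-$, and $A$ has no zeros in it.
Cauchy's theorem, \eqref{asy} and Jordan's lemma give
\begin{equation}\label{sd}
\Big|\int_{-\infty}^{s(h)}A^{-2}ds\Big|\le\int_{\gamma_h}e^{\Re L}\,|dz| .
\end{equation}

Let $\mathcal R$ be the union of the curves $\gamma_h$. The function $L$ maps
it injectively into the half-strip
$\{\Re\omega\le0,\ -21\pi\le\Im\omega\le-20\pi\}$. Hence
\[
\iint_{\mathcal R}e^{\frac12\Re L}|L'|^2\le2\pi .
\]
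If $z\in\gamma_h$ and $\Re L(z)\ge-n$, then $s(h)\in X_n$, and $|w|\le Cn$ on
the arc from $s(h)$ to $z$, by \eqref{L}. Theorem \ref{diam} shows that $z$ is
within $C\sqrt n$ of $X_n$. By Lemma \ref{middle} the set of all such $z$ has
area at most $Cne^n$. Therefore
\[
\iint_{\mathcal R}e^{\frac32\Re L}\le C\sum_{n\ge1}ne^ne^{-\frac32(n-1)}\le C .
\]
The integral over $h$ of the right side of \eqref{sd} is
$\iint_{\mathcal R}e^{\Re L}|L'|$. By the Cauchy--Schwarz inequality it is at
most $C$. We take $s_-=s(h)$ for a suitable $h$.

The right tail is the complex conjugate of the integral of $(A^\#)^{-2}$. The
second row of $T^{-1}$ is $(-B,A^\#)$, and $E^{-1}=A^\#-Bf_1$. On
$\R\cup\Omega_+$ the function $-w+2\log(1-f_1B/A^\#)$ is thus a branch of
$\log(A^\#)^{-2}-i\kappa$. It satisfies \eqref{L} with $-u$ in place of $u$,
and its imaginary part increases to the right of $I_0$. The same argument
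applies, with $h\in[20\pi,21\pi]$, the direction $\pi/4$, and the second line
of \eqref{asy}.
\end{proof}

Lemmas \ref{middle} and \ref{tails} show that $|K(P;Q)|\le C$ when $t-t'=1$.
Together with Section 2, this proves Theorem \ref{T3}.

\section{Conclusion of the proof of main results.}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $q$ first be a Schwartz solution. Define the linear operator
$(\mathcal Kg)(t)=V_t^*V_0g$, so that $q=\mathcal Kq_0$. By Theorem \ref{T3},
$V_t^*V_0$ is a contraction on $L^2$ and has norm at most $C|t|^{-1/2}$ from
$L^1$ to $L^\infty$. The Riesz--Thorin theorem gives
\begin{equation}\label{lin1}
\|(\mathcal Kg)(t)\|_{p'}\le C|t|^{\frac12-\frac1p}\|g\|_p,\qquad 1\le p\le2 .
\end{equation}
Next we use the standard duality argument (see \cite{KT}). For
$H\in C_0^\infty(\R^2)$, \eqref{ker} and the Hardy--Littlewood--Sobolev
inequality give
\[
\Big\|\int V_tH(t)\,dt\Big\|^2
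\le C\iint\frac{\|H(t)\|_1\|H(t')\|_1}{|t-t'|^{1/2}}\,dt\,dt'
\le C\|H\|_{L^{4/3}_tL^1_x}^2 .
\]
Pairing this vector with $V_0g$, we obtain
\begin{equation}\label{lin2}
\|\mathcal Kg\|_{L^4_tL^\infty_x}\le C\|g\|_2 .
\end{equation}

Now put $g=q_0$. This proves \eqref{disp}, and \eqref{str} with $k=4$, for
Schwartz solutions. For $q_0\in L^p$, $1<p\le2$, take Schwartz data converging
to $q_0$ in $L^p$. The solutions converge at each time in
$H^{\frac12-\frac1p}$, by \cite{Ts} and \cite{HKV}. The constants do not depend
on the solution, so the estimates pass to the limit by lower semicontinuity.
For $p=1$ we approximate in $L^1\cap L^2$ instead. The other cases of
\eqref{str} follow from H\"older's inequality and the conservation of mass.
\end{proof}

The last proof uses the equal-mass decomposition of Christ and Kiselev
\cite[Lemma A.3]{CK}.

\begin{proof}[Proof of Theorem \ref{T4}]
Take Schwartz data $q_{0,n}\to q_0$ in $L^p$, with kernels $K_n$ and operators
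$\mathcal K_n$. Along a subsequence, $|t|^{1/2}K_n(x,t;y,0)$ converges weak-$*$
in $L^\infty(\R^3)$. This defines $K$, and an operator $\mathcal K$ on
$L^1\cap L^p$. If $p=2$ it inherits \eqref{lin2}. If $p<2$ it inherits
\eqref{lin1} for a.e.\ $t$, and by separability the exceptional set does not
depend on $g$. So $\mathcal K$ extends to $L^p$. Since the $\mathcal K_n$ are
uniformly bounded, $\mathcal K_nq_{0,n}\to\mathcal Kq_0$ as distributions on
$\{t\ne0\}$. Thus $q=\mathcal Kq_0$.

If $p=2$, let $Y=L^4_tL^\infty_x$ and $k=4$. If $p<2$, fix $t$ and let
$Y=L^{p'}_x$ and $k=p'$. In both cases $k>p$ and
\[
\big\|\max_l|H_l|\big\|_Y^k\le\sum_l\|H_l\|_Y^k .
\]
Let $\|g\|_p=1$. By repeated bisection, divide $\R$ for each $m\ge0$ into $2^m$
intervals $I_{m,l}$ with $\int_{I_{m,l}}|g|^p=2^{-m}$. If $R$ is an endpoint of
one of them, $(-\infty,R)$ is a union of such intervals, at most one for each
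$m$. Hence almost everywhere
\[
|\mathcal K(g\chi_{(-\infty,R)})|\le\sum_{m\ge0}\max_l|\mathcal K(g\chi_{I_{m,l}})| .
\]
The function on the left is the modulus of
$\mathcal K(g\chi_{(-\infty,0)})+\int_0^RKg\,dy$. It is continuous in $R$, and
constant on intervals where $g$ vanishes, so the inequality holds for all $R$.
Therefore
\[
\Big\|\sup_R|\mathcal K(g\chi_{(-\infty,R)})|\Big\|_Y
\le\|\mathcal K\|_{L^p\to Y}\sum_{m\ge0}2^{m(\frac1k-\frac1p)} .
\]
The series converges, and the maximal estimates of the theorem follow by taking
differences. Apply them to $q_0\chi_{\{|y|>R_0\}}$ and let $R_0\to\infty$. We
see that the truncated integrals converge almost everywhere. Their limit is
$\mathcal Kq_0=q$.
\end{proof}

\end{document}
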